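\documentclass{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=3cm]{geometry}

\title{A Tempered Betti Geometric Langlands Equivalence for $\mathrm{GL}_n$ over the Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Gv}{\check{G}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
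\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\temp}{\mathrm{temp}}
\newcommand{\Det}{\mathrm{det}}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Kir}{Kir}
\DeclareMathOperator{\Whit}{Whit}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Tilt}{Tilt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Four}{Four}
\DeclareMathOperator{\Poinc}{Poinc}
\DeclareMathOperator{\For}{For}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SSu}{SS}
\DeclareMathOperator{\rk}{rk}
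\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\begin{document}

\begin{abstract}
The Betti geometric Langlands conjecture can be posed with arbitrary coefficients, but its proof passes through $D$-modules and is confined to characteristic zero.
We prove the tempered part of the conjecture for $\GL_n$ with integer coefficients, on a curve of any genus and with no prime excluded.
In particular, the endomorphisms of the Whittaker sheaf on $\Bun_n$ are the functions on the derived character stack over $\Z$, and every local system over every commutative ring has a Whittaker-normalized Hecke eigensheaf.
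The proof uses the Kirillov model and a Betti geometric Casselman--Shalika equivalence to show that the algebra measuring the failure of the statement is idempotent.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Whittaker Sheaves with Integer Coefficients}

The geometric Casselman--Shalika equivalence identifies Whittaker sheaves on the affine Grassmannian with representations of the dual group \cite{FGV1, BGMRR}.
The Kirillov model of Gaitsgory and Lysenko \cite{GaiW, GL} makes Whittaker sheaves available in the analytic topology.
Sandvik \cite{San} used it to prove the equivalence with coefficients in any noetherian ring of finite global dimension, and a motivic version appears in \cite{CvdHS}.
Together with geometric Satake \cite{MV} and the integral Arkhipov--Bezrukavnikov equivalence of Dhillon--Taylor \cite{DT}, this places much of the local theory over $\Z$.

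In the geometric Langlands program the Casselman--Shalika equivalence serves a global purpose: it turns the Whittaker coefficients of an automorphic sheaf into a sheaf on the stack of local systems.
This paper concerns the resulting global statement over $\Z$.

\subsection{The Tempered Geometric Langlands Equivalence}

Let $X$ be a smooth connected projective complex curve, and let $\Bun$ be the stack of rank $n$ vector bundles on $X$.
Write $\sD$ for the derived category of all sheaves of abelian groups on $\Bun$, and $\sC \subset \sD$ for the subcategory of sheaves with singular support in the global nilpotent cone.

Let $\Gv = \GL_n$ over $\Z$, and let $\Loc$ be the derived stack over $\Z$ of $\Gv$-local systems on $X(\C)$.
A base point of $X$ turns each representation $V$ of $\Gv$ into a perfect complex $\cE_V$ on $\Loc$.
Let $\sQ$ be the ind-completion of the thick subcategory generated by the $\cE_V$.
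After tensoring with $\C$, it becomes the category of quasi-coherent complexes on $\Loc_{\C}$.

The Hecke functors $V \star (-)$ extend to an action of $\sQ$ on $\sC$.
The first Whittaker coefficient $c_* : \sC \to \Z\text{-mod}$ is corepresented by the \emph{Whittaker sheaf} $\cW$.
The \emph{tempered} category $\sC^{\temp} \subset \sC$ is the localizing subcategory generated by the $V \star \cW$.
Equivalently, it is the quotient of $\sC$ by the sheaves whose Whittaker coefficients $c_*(V \star -)$ all vanish.

With complex coefficients, the Betti conjecture of Ben-Zvi--Nadler \cite{BZN} was proved in \cite{GLC}.
Its tempered part says that $\sQ \otimes \C \cong \sC^{\temp} \otimes \C$.
Our main theorem removes the restriction on coefficients.

\begin{theorem}\label{thm:1}
For every $X$ and $n$, the action on $\cW$ is an equivalence of categories
\[ \sQ \stackrel{\sim}{\to} \sC^{\temp}. \]
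In other words, for all representations $V, V'$ of $\Gv$ on finitely generated free $\Z$-modules,
\[ \RHom (V \star \cW, V' \star \cW) \cong R\Gamma (\Loc, \cE_V^{\vee} \otimes \cE_{V'}). \]
The same holds after extension of scalars to any commutative ring.
\end{theorem}

Call a sheaf \emph{cuspidal} if it is right orthogonal to all $!$-Eisenstein series from maximal parabolic subgroups.

\begin{corollary}\label{cor:1}
Let $\Bbbk$ be any commutative ring and $\sigma : \pi_1 (X) \to \GL_n (\Bbbk)$ any homomorphism.
\begin{enumerate}
\item The functor $c_*$ is an equivalence from tempered Hecke eigensheaves with eigenvalue $\sigma$ to complexes of $\Bbbk$-modules. In particular, there is a unique tempered $\sigma$-eigensheaf with Whittaker coefficient $\Bbbk$.
\item The Langlands functor $\sC \to \sQ$, right adjoint to the action on $\cW$, is fully faithful on cuspidal sheaves. A cuspidal $\sigma$-eigensheaf is determined by its first Whittaker coefficient.
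\end{enumerate}
\end{corollary}

As in \cite{GLC}, the theorem says that a certain algebra $\cA \in \sQ$ is the unit.
We use the result of \cite{GLC} that this holds over $\C$.
Three difficulties arise over $\Z$.
\begin{enumerate}
\item The algebra $\cA$ could have torsion, and the tools of \cite{GLC}, such as Kac--Moody localization and opers, are not available to control it.
We show instead that $\cA$ is \emph{idempotent}. This comes from the Fourier expansion along the mirabolic subgroup, carried out in the Kirillov model.
\item The sheaf $\cW$ is not cuspidal, so its Fourier expansion has degenerate terms.
We allow a pole of order $m$ in the expansion and prove that their Whittaker coefficients then lie in degrees at most $-m + O(1)$. This estimate is the main geometric step.
\item An idempotent algebra could still be a proper localization, such as $\cO [1/\ell]$.
Artin vanishing shows that $\cA$ is connective, so it can only remove divisors. Steinberg modules then show that it removes no fiber of $\Loc$ over $\Z$.
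\end{enumerate}

\begin{remark}
The geometric Fourier expansion for $\GL_n$ is due to Drinfeld and Laumon \cite{Lau1}, and we use it in the form given by Gaitsgory \cite{GaiV}.
It produces eigensheaves for irreducible local systems over fields of characteristic zero \cite{FGV2, GaiV} and of odd characteristic \cite{GaiJ}.
For $D$-modules, Beraldo \cite{Ber} used it to prove that the extended Whittaker coefficient functor of \cite{GaiO}, which retains the degenerate terms, is fully faithful.
F\ae rgeman--Raskin \cite{FR} related temperedness to Whittaker coefficients and proved exactness of the latter.
The use of tilting modules for an integral spectral action follows Fargues--Scholze \cite{FS}.

We treat only $\GL_n$ and only the tempered category. We do not prove an integral version of the statement that all of $\sC$ is a category of ind-coherent sheaves.
\end{remark}

\section{Bundles and Local Systems}

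\subsection{Notation}

Let $g$ be the genus of $X$ and $\Omega$ its canonical bundle, and fix $x_0 \in X$.
Put $b = \dim \Bun$.
Unless stated otherwise, categories are presentable stable $\Z$-linear $\infty$-categories, and tensor products are derived.
We write $f^R$ for the right adjoint of $f$.
If $f$ is a functor out of a colimit of categories, with components $f_a$, then
\begin{equation}\label{eq:colim}
f f^R \cong \colim_a f_a f_a^R,
\end{equation}
because the colimit is also the limit along the right adjoints.

Let $\Lambda^i$ be the exterior powers of the standard representation of $\Gv$, so that $\Det = \Lambda^n$.
Let $\Tilt$ be the additive category of summands of finite sums of tensor products of the $\Lambda^i$ and $\Det^{-1}$.
These tilting modules have no higher Ext groups between them, and they generate the bounded derived category of finitely generated $\Gv$-modules \cite{Jan}.
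Let $\Rep$ be the ind-completion of that derived category. It is the category of $\Z$-linear presheaves of complexes on $\Tilt$.
Let $\Pol = \bigoplus_{d \geq 0} \Pol_d$ be the subcategory generated by tensor products of the $\Lambda^i$, graded by polynomial degree.
Then $\Rep = \Pol [\Det^{-1}]$ is the colimit of $\Pol$ along multiplication by $\Det$.

\subsection{Sheaves}

Our stacks are Artin stacks locally of finite type over $\C$ with affine stabilizers.
We write $\Shv (Y)$ for the derived category of all sheaves of abelian groups in the analytic topology, with its six operations (see \cite{HM}).
For a variety $Y$, we write $\LS (Y) \subset \Shv(Y)$ for the locally constant complexes.

A sheaf is \emph{weakly constructible} if it is locally constant along an algebraic stratification; its stalks may be arbitrary.
Every object of $\sC$ is weakly constructible for one fixed stratification, since the nilpotent cone is Lagrangian, and $\sC$ is stable under colimits and perverse truncation.
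We write $\cF \leq a$ if $\cF$ is weakly constructible and lies in perverse degrees at most $a$.
The following facts need no finiteness of stalks \cite{KS, Sch}.
\begin{enumerate}
\item[(S1)] The six operations along morphisms of finite type preserve weak constructibility. For a fixed stratification of a variety, $f^!$ and $f_*$ commute with colimits of weakly constructible sheaves, and the $!$-stalks detect isomorphisms.
\item[(S2)] If $f$ is representable with fibers of dimension at most $d$, then $f^*$ and $f_!$ raise the upper bound by at most $d$. If $f$ is affine, $f_*$ does not raise it. Hence $!$-restriction to the zero locus of $d$ functions raises it by at most $d$. For a representable map $f : Y' \to Y$ of smooth stacks, $f^!$ raises it by at most $\dim Y - \dim Y'$.
\item[(S3)] If $Y$ is of finite type and $\cF, \cG \leq 0$, then $R\Gamma_c (Y, \cF \otimes \cG) \leq 0$.
\end{enumerate}

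\subsection{Hecke Functors}

For a finite set $J$, geometric Satake over $\Z$ and fusion \cite{MV} give a monoidal functor from $\Tilt^{J}$ to kernels on the Hecke stack over $X^J$, compatibly with maps of finite sets.
These kernels are perverse relative to $X^J$, so their mapping spaces are discrete and the compatibilities are automatically coherent.
They extend by colimits to $\Rep^{\otimes J}$.
For $V \in \Rep^{\otimes J}$ and $\cF \in \sD$, we obtain $V \star \cF \in \Shv (X^J \times \Bun)$.
We write $V_x \star \cF$ for its $*$-fiber at $x \in X^J$, dropping the subscript when $x = x_0$ and no confusion can arise.
For $\cG \in \Shv (X^J)$, we write $V \star_{\cG} \cF \in \sD$ for the pushforward of $\cG \otimes (V \star \cF)$.
Our convention is that $\Lambda^i$ acts by pulling back from $M$ and pushing forward to $(x, M')$ along
\[ \{ (x, M \subset M' \subset M(x)) : \operatorname{length} M'/M = i \}, \]
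with the shift $[i(n-i)]$.

In characteristic zero, the next lemma is due to Nadler--Yun \cite{NY} and to \cite{AGKRRV}.

\begin{lemma}\label{lem:lisse}
For $\cF \in \sD$, the following are equivalent:
\begin{enumerate}
\item $\cF \in \sC$;
\item $V \star \cF \in \LS (X^J) \otimes \sC$ for all $J$ and $V$;
\item $\Lambda^i \star \cF$ is locally constant along $X$ for all $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Regard $\Lambda^i$ as a kernel on two copies of $X \times \Bun$, applied to $\Z_X \boxtimes \cF$.
Its conormal correspondence relates a covector $(x, \eta; M, \varphi)$ to $(x, \eta'; M', \varphi')$ when the Higgs fields agree away from $x$ and $\eta' - \eta = \pm \tr (\varphi \mid M'/M)$.
The trace vanishes if $\varphi$ is nilpotent.
The singular support estimates for smooth pullback and proper pushforward therefore show that (1) implies (2). Clearly (2) implies (3).

Suppose that $(M, \varphi) \in \SSu (\cF)$ and that $\varphi_x$ is not nilpotent.
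Let $\alpha$ be an eigenvalue of $\varphi_x$ of largest modulus, let $i$ be its multiplicity, and let $M'/M$ be its generalized eigenspace.
After adding level structure away from $x$, we may work on smooth varieties.
Put $p = (x, 0; M, \varphi)$ and $p' = (x, \pm i \alpha; M', \varphi')$.
The sum of the generalized eigenspaces for eigenvalues near $\alpha$ depends holomorphically on the point and the Higgs field, on either side.
So near $(p, p')$ the correspondence is the graph of a contact transformation.
Moreover, $p$ is the only covector with $\eta = 0$ that is related to $p'$, because $i$ eigenvalues can sum to $i \alpha$ only if they all equal $\alpha$.
Thus at $p'$, the sheaf $\Lambda^i \star \cF$ is the microlocal composition of $\Z_X \boxtimes \cF$ at $p$ with an invertible kernel \cite[\S\S 7.2--7.3]{KS}.
Hence $p' \in \SSu (\Lambda^i \star \cF)$, and (3) fails since $i \alpha \neq 0$.
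\end{proof}

\begin{lemma}\label{lem:projector}
The inclusion $\sC \subset \sD$ has a left adjoint $P$, which commutes with the functors $V \star_{\cG} (-)$.
It preserves every presentable localizing subcategory $\sD_0 \subset \sD$ that is stable under these functors.
\end{lemma}
\begin{proof}
Let $\cG$ run over the cones of the maps $\Z_U \to \Z_{U'}$ for nested open discs in $X$.
For $V \in \Tilt$ we have
\[ \RHom (V^{\vee} \star_{\cG} \cF', \cF) \cong \RHom (\cG \boxtimes \cF', V \star \cF [2]). \]
If $\cF \in \sD_0$, then $V \star \cF \in \Shv (X) \otimes \sD_0$.
So $V \star \cF$ is locally constant along $X$ exactly when these complexes vanish for all $\cG$ and all $\cF' \in \sD_0$.
By Lemma \ref{lem:lisse}, $\sC \cap \sD_0$ is the right orthogonal in $\sD_0$ of the objects $V^{\vee} \star_{\cG} \cF'$, and these objects are left orthogonal to all of $\sC$.
Localizing $\sD_0$ at them therefore computes a left adjoint to $\sC \subset \sD$ on $\sD_0$.
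For $\sD_0 = \sD$ this constructs $P$.
Hecke functors commute with each other, so they preserve $\ker P$. They also preserve $\sC$, so they commute with $P$.
\end{proof}

\subsection{The Spectral Action}\label{subsec:spectral}

Let $R = \cO (\Gv^{2g}) \otimes_{\cO (\Gv)} \Z$, formed using the product of commutators, so that $\Loc = [\operatorname{Spec} R / \Gv]$.
We regard a $\Gv$-module as an object of $\Rep$ by writing it as the union of its finitely generated submodules.
By the Koszul resolution, $R$ is a finite complex of $\Gv$-modules.
Hence $\RHom_{\Rep} (V, V' \otimes R) = R\Gamma (\Gv, V^{\vee} \otimes V' \otimes R)$ for $V, V' \in \Tilt$, and $\sQ$ is the category of $R$-modules in $\Rep$.

For a symmetric monoidal category $\mathsf{A}$, let $\mathsf{A}^{\otimes X}$ be its tensor with the homotopy type of $X$, in symmetric monoidal categories.
Since $\Rep$ is the category of $\cO (\Gv)$-modules in $\Rep \otimes \Rep$, the usual cell decomposition of $X$ gives $\Rep^{\otimes X} = \sQ$.
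An action of $\mathsf{A}^{\otimes X}$ on $\sC$ is the same as a family of monoidal functors $\mathsf{A}^{\otimes J} \to \operatorname{End} (\sC) \otimes \LS (X^J)$, natural in $J$.
This is a formal statement about colimits \cite[\S 1]{GKRV}.
So Lemma \ref{lem:lisse} gives an action of $\sQ$ on $\sC$, the integral form of the action of \cite{NY}.

Put $\sQ^+ = \Pol^{\otimes X}$. As $X$ is connected, inverting $\Det$ at $x_0$ inverts it at every point. Thus
\begin{equation}\label{eq:invert}
\sQ = \colim \left( \sQ^+ \xrightarrow{\Det_{x_0}} \sQ^+ \xrightarrow{\Det_{x_0}} \cdots \right).
\end{equation}

We need a version of $\sQ^+$ that acts on all of $\sD$.
Let $a = (J \twoheadrightarrow K)$ run over surjections of finite sets, with a weight $d_j \geq 1$ attached to each $j \in J$.
A morphism $a \to a'$ is a factorization $J \twoheadrightarrow J' \twoheadrightarrow K' \twoheadrightarrow K$, where weights add along $J \to J'$.
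Set
\[ \sH (X) = \colim_a \; \bigotimes_{j \in J} \Pol_{d_j} \otimes \Shv (X^K), \]
with transition functors given by tensor product and by pushforward along diagonals.
The summand of total weight $d$ is linear over sheaves on the symmetric power $X^{(d)}$.

\begin{lemma}\label{lem:ran}\quad
\begin{enumerate}
\item For a finite set $S$ in place of $X$, we have $\sH (S) = \Pol^{\otimes S}$.
\item The Hecke action of $\sH (X)$ on $\sC$ factors through a functor $\loc : \sH (X) \to \sQ^+$ with $\loc \circ \loc^R \cong \mathrm{id}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The category $\sH (S)$ is a direct sum over weight functions $(d_s)$ on $S$.
Each summand is a colimit over the twisted arrow category of weighted sets surjecting onto the support of $(d_s)$.
The diagram depends only on the source $J$, the projection to the source is cofinal, and the support itself is a final object. This proves (1).

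Replace $\Shv$ by $\LS$ in the definition of $\sH (X)$, and pushforwards by the left adjoints of $!$-restriction.
The resulting category maps to $\Pol^{\otimes X}$.
This map is an equivalence, since both sides commute with sifted colimits in the homotopy type of $X$ and agree on finite sets by (1).
The left adjoints $\Shv (X^K) \to \LS (X^K)$ now define $\loc$, and the action factors through it by Lemma \ref{lem:lisse}.
Its right adjoint is a limit of fully faithful functors.
\end{proof}

\section{The Kirillov Model}

\subsection{Definition and First Properties}

We use the Kirillov model in its form as a quotient category, as in \cite{CvdHS}.
For a stack $Y$ with an action of $\G_m$, let $\G_m$ act on $\G_a$ by dilation and set
\[ \Kir (Y) = \Shv ([Y \times \G_a / \G_m]) \,/\, \Shv ([Y / \G_m]). \]
Thus we kill the sheaves that are constant along $\G_a$.
The $!$- and $*$-models of \cite[\S 3]{San} correspond to the two orthogonals of this subcategory.
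For an equivariant map $f$, the functors $f^*, f_*, f_!, f^!$ preserve the subcategory, so they descend to $\Kir$ together with their adjunctions and base change isomorphisms.
The perverse $t$-structure on weakly constructible sheaves descends as well; we measure degrees on $Y \times \G_a$.

A sheaf $\cF$ on $[Y/\G_m]$ gives an object of $\Kir (Y)$ supported on $Y \times \{0\}$.
Additive $!$-convolution along $\G_a$ gives a tensor product.
If $\chi : Y \to \G_a$ has weight one, we write $\exp (\chi)$ for the constant sheaf on its graph.
Tensoring with $\exp (\chi)$ is translation by $\chi$, so it is $t$-exact, and $\exp (\chi + \chi') = \exp (\chi) \otimes \exp (\chi')$.

Facts (S1) and (S2) hold in $\Kir$, and (S3) holds with the bound $1$ in place of $0$.
Vanishing and degree bounds can be checked after forgetting the $\G_m$-equivariance, and we do so without comment.

\begin{lemma}\label{lem:kir}\quad
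\begin{enumerate}
\item If $\G_m$ acts trivially on $Y$, then $\Shv (Y) \to \Kir (Y)$ is a $t$-exact equivalence.
\item Suppose that $\G_a$ acts on $Y$, that $\cF$ is equivariant, and that $\chi (s \cdot y) = \chi (y) + s$. Then $R\Gamma_c (Y, \exp (\chi) \otimes \cF) = 0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $j$ be the inclusion of the open point of $[\G_a / \G_m]$.
By the contraction principle, the sheaves $j_! \cF$ form the right orthogonal of the subcategory being killed, and the two together generate.
In the quotient, $j_! \cF [1]$ is isomorphic to $\cF$ placed at $0$.
This proves (1); compare \cite[\S 3.2]{San}.
In (2), the sheaf $\chi_! \cF$ on $\G_a$ is translation equivariant, hence constant.
\end{proof}

\subsection{Fourier Transform}

Let $\mathbf{E}$ and $\mathbf{E}^{\vee}$ be equivariant vector bundles of rank $r$ with a perfect pairing of weight one.
Define $\Four : \Kir (\mathbf{E}) \to \Kir (\mathbf{E}^{\vee})$ by $\Four (\cK) = \mathrm{pr}_{2!} (\exp \langle -,- \rangle \otimes \mathrm{pr}_1^* \cK) [r]$.

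\begin{lemma}\label{lem:fourier}
The functor $\Four$ is a $t$-exact equivalence.
\end{lemma}
\begin{proof}
By base change and Lemma \ref{lem:kir}(2), the transform for the opposite pairing is inverse to $\Four$.
So $\Four$ is the right adjoint of that transform, and it can also be computed with $\mathrm{pr}_{2*}$.
By (S2), $\Four$ is right $t$-exact. The same applies to its inverse.
\end{proof}

\section{Whittaker Sheaves}

\subsection{Geometry}\label{subsec:geometry}

We follow \cite[\S 4]{GaiV}.
Fix a line bundle $L$ and put $L_i = L \otimes \Omega^{1-i}$.
For $1 \leq k \leq n$, let $\cY_k$ classify a bundle $M$ together with nonzero maps
\[ \kappa_i : L_1 \otimes \cdots \otimes L_i \to \Lambda^i M \qquad (1 \leq i \leq k) \]
satisfying the Pl\"ucker relations.
Let $\cY_k^{\ex}$ be the variant in which $\kappa_k$ may be zero.
We have forgetful maps $\rho_k : \cY_k \to \cY_1$ and $\pi_k : \cY_k \to \Bun$.
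A point of $\cY_k$ determines subbundles $M_1 \subset \cdots \subset M_k \subset M$ with $M_i / M_{i-1} = L_i (D_i)$, where $D_1 + \cdots + D_i$ is the divisor of zeros of $\kappa_i$.

Let $y \in X$ avoid these divisors.
Let $U_k$ be the group of automorphisms of $M$ over the punctured formal disc at $y$ that preserve the flag $M_1 \subset \cdots \subset M_{k-1} \subset M$ and induce the identity on its graded pieces.
Regluing $M$ by such an automorphism preserves the $\kappa_i$.
This defines a groupoid over the open substack where $y$ avoids the $D_i$.
It is a union of smooth groupoids whose fibers are affine spaces.
Let $\chi_k : U_k \to \G_a$ be the sum of the residues of the matrix entries $L_{i+1} \to L_i$ for $i < k$.
The same definitions make sense on $\cY_k^{\ex}$, with $y$ only required to avoid $D_1, \dots, D_{k-1}$.

Let $\G_m$ rescale the $L_i$, trivially on $L_1$, in such a way that $\chi_k$ has weight one.
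Define $\Whit_k \subset \Kir (\cY_k)$ and $\Whit_k^{\ex} \subset \Kir (\cY_k^{\ex})$ to be the full subcategories of objects that are $(U_k, \exp (\chi_k))$-equivariant for every $y$.
By Lemma \ref{lem:kir}(1), $\Whit_1 = \Shv (\cY_1)$.
An object of $\Kir (\cY_k)$ is \emph{degenerate} if its pushforward along the zero section $\cY_k \to \cY_{k+1}^{\ex}$ lies in $\Whit_{k+1}^{\ex}$.

Since the groups are contractible, equivariance can be checked on each orbit.
By strong approximation, an orbit in $\cY_k$ consists of the points with given $D_i$ and given pair $M_k / M_{k-1} \subset M / M_{k-1}$.
By the residue theorem, $\chi_k$ kills the stabilizer if and only if
\begin{equation}\label{eq:relevant}
D_1 \leq D_2 \leq \cdots \leq D_k.
\end{equation}
In that case $\chi_k$ induces a function $\chi$ on the orbit, the sum of the images in $H^1 (X, \Omega) = \C$ of the extension classes of the $M_{i+1} / M_{i-1}$.
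The equivariant objects on the orbit are then the constant multiples of $\exp (\chi)$. On the other orbits they vanish.
In particular, the condition does not depend on $y$.

\subsection{The Fourier Expansion}

The following is the main result of \cite[\S 5]{GaiV}.
We recall the proof, to make clear that it uses only Lemmas \ref{lem:kir} and \ref{lem:fourier}.
It applies equally after taking the product with any stack.

\begin{proposition}\label{prop:mirabolic}
For $1 \leq k < n$, $!$-pushforward is a $t$-exact equivalence $\Whit_{k+1}^{\ex} \to \Whit_k$.
\end{proposition}
\begin{proof}
Work over the open substack of $\cY_k$ attached to a point $y$.
The quotient $U_{k+1} / U_k$ consists of the Laurent series at $y$ with values in $\mathcal{H}om (M/M_k, L_k)$.
Let $\mathbf{E}_a$ be the vector bundle of polar parts of order at most $a$.
Its dual is the bundle of jets of maps $L_{k+1} \to M/M_k$.
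Over a quasi-compact open substack and for large $a$, taking the jet of $\kappa_{k+1}$ is a closed embedding $\cY_{k+1}^{\ex} \to \mathbf{E}_a^{\vee}$.

Let $\cK \in \Whit_k$. Pull it back along the action of $U_{k+1}$ and twist by $\exp (-\chi_k)$.
By $U_k$-equivariance, the result descends to an object $\widetilde{\cK}$ on $\mathbf{E}_a$.
Put $\cK^{\sharp} = \Four^{-1} (\widetilde{\cK} [\rk \mathbf{E}_a])$.
This operation is $t$-exact, since the action map is smooth.
The pushforward of $\cK^{\sharp}$ to $\cY_k$ is the restriction of $\widetilde{\cK}$ to the zero section, which is $\cK$.

By the description of orbits, $\widetilde{\cK}$ vanishes on a fiber of $\mathbf{E}_a$ unless (\ref{eq:relevant}) holds.
If it holds, $\widetilde{\cK}$ is constant along the kernel of $\mathbf{E}_a \to \Ext^1 (M/M_k, L_k (D_k))$.
By Serre duality, $\cK^{\sharp}$ is then supported on jets of global maps $L_{k+1} (D_k) \to M/M_k$.
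These lie in $\cY_{k+1}^{\ex}$, because all $D_i \geq D_1 \geq 0$.
The Fourier transform turns translation into twisting by the pairing, so $\cK^{\sharp} \in \Whit_{k+1}^{\ex}$.

Conversely, suppose that $\cK$ is the pushforward of $\cK' \in \Whit_{k+1}^{\ex}$.
Equivariance and base change give $\widetilde{\cK} [\rk \mathbf{E}_a] \cong \Four (\cK')$, so $\cK^{\sharp} \cong \cK'$.
Thus $\sharp$ is inverse to pushforward. In particular it is independent of $a$ and $y$.
\end{proof}

\begin{corollary}\label{cor:expansion}
The functor $\rho_{k!} : \Whit_k \to \Shv (\cY_1)$ is fully faithful and right $t$-exact.
For $\cK \in \Shv (\cY_1)$, the cone of $\rho_{n!} \rho_{n!}^R \cK \to \cK$ is a successive extension of objects $\rho_{k!} \cK_k$, where $1 \leq k < n$ and $\cK_k$ is degenerate.
If $\cK$ is weakly constructible, so are $\rho_{n!}^R \cK$ and the $\cK_k$. If $\cK \leq a$, then $\cK_k \leq a$.
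\end{corollary}
\begin{proof}
For $k = 1, \dots, n-1$ in turn, apply the triangle $j_! j^* \to \mathrm{id} \to i_* i^*$ for the decomposition $\cY_{k+1}^{\ex} = \cY_{k+1} \sqcup \cY_k$.
\end{proof}

Enlarging $M$ preserves the $\kappa_i$, so the Hecke functors of polynomial representations act on sheaves on $\cY_k$, compatibly with $\pi_{k!}$.
The functor $\Det_x^{-1}$ also acts, at the cost of replacing $L$ by $L(-x)$.
These functors commute with regluing at other points, so they preserve Whittaker objects and degenerate objects.

\subsection{The Casselman--Shalika Equivalence}

Take $L = \cO_X$ and $k = n$.
For $\lambda = (D_1 \leq \cdots \leq D_n)$, the corresponding orbit $\cN_{\lambda}$ classifies bundles with a flag whose graded pieces are identified with the $\Omega^{1-i} (D_i)$.
Let $\Delta_{\lambda}$ be the $!$-extension of $\exp (\chi) [\dim \cN_{\lambda}]$.
Put $\cN = \cN_0$ and $\delta = \Delta_0$.
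No other orbit in the closure of $\cN$ satisfies (\ref{eq:relevant}), so $\delta$ is also the $*$-extension.

The divisor of $\kappa_n$ maps $\cY_n$ to $\bigsqcup_d X^{(d)}$.
Let $\Whit_D$ be the Whittaker category of the fiber over $D = \sum_{x \in S} d_x x$.
The next statement is the theorem of \cite{San} for $\GL_n$, in the model of \cite{FGV1}.
We prove it directly, which is shorter than comparing the two models.

\begin{proposition}\label{prop:cs}
The action on $\delta$ is an equivalence $\bigotimes_{x \in S} \Pol_{d_x} \to \Whit_D$.
\end{proposition}
\begin{proof}
Allow the $\kappa_i$ to have poles on $S$, so that all of $\Rep^{\otimes S}$ acts.
We first compute the stalk of $\Lambda^i_x \star \Delta_{\lambda}$ at a point $M' \in \cN_{\mu}$.
The Grassmannian of subsheaves $M \subset M'$ is a union of Schubert cells indexed by $\epsilon \in \{0,1\}^n$ with sum $i$, and $M \in \cN_{\mu - \epsilon x}$ on the cell $\epsilon$.
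This cell has dimension $a = \# \{ j < j' : \epsilon_j > \epsilon_{j'} \}$.
If $\lambda = \mu - \epsilon x$, then $\chi (M) = \chi (M')$ on the cell, since the two flags have a common splitting near $x$.
Also $\dim \cN_{\mu} - \dim \cN_{\lambda} = i(n-i) - 2a$ by Riemann--Roch.
Hence $\Lambda^i_x \star \Delta_{\lambda}$ is a successive extension of the $\Delta_{\lambda + \epsilon x}$ satisfying (\ref{eq:relevant}), each occurring once.
This is the Pieri rule.

Let $V$ be a representation of $\Gv^S$ that is a tensor product of exterior powers and inverse determinants.
The complex $\RHom (\Delta_{\mu}, \delta)$ is $\Z$ if $\mu = 0$ and zero otherwise.
By the Pieri rule, $\RHom (\delta, V \star \delta) = \RHom (V^{\vee} \star \delta, \delta)$ is therefore a free $\Z$-module in degree $0$, of the same rank as $V^{\Gv^S}$.
To see that
\begin{equation}\label{eq:invariants}
V^{\Gv^S} \to \Hom (\delta, V \star \delta)
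\end{equation}
is bijective, it suffices to show that it is injective modulo every prime $\ell$.

Let $V'$ be any finite-dimensional representation over $\F_{\ell}$.
Then $\RHom (\delta, V' \star \delta)$ is dual to the compactly supported cohomology of the semi-infinite orbit through the base point of the affine Grassmannian, with coefficients in $\exp (\chi)$ times the Satake sheaf of $V'^{\vee}$.
That orbit meets each spherical orbit in at most half its dimension \cite[Theorem 3.2]{MV}.
So $\RHom (\delta, V' \star \delta)$ lies in degrees $\geq 0$.
Take $V'$ to be the quotient of $V \otimes \F_{\ell}$ by a nonzero invariant vector.
The long exact sequence shows that this vector has nonzero image under (\ref{eq:invariants}).

By rigidity, the functor is now fully faithful on tilting modules.
Their images are compact by (S1), and they generate $\Whit_D$ by the Pieri rule and induction on the dominance order.
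\end{proof}

\begin{proposition}\label{prop:cs_families}
Let $f : \sH (X) \to \Whit_n$ be the action on $\delta$.
If $\cK \in \Whit_n$ is weakly constructible, then $f f^R \cK \to \cK$ is an isomorphism.
\end{proposition}
\begin{proof}
Fix the degree $d$. There are finitely many isomorphism classes of indices $a = (J \twoheadrightarrow K)$, and each $\Pol_{d_j}$ has finitely many generators.
So the objects $f_a f_a^R \cK$ in (\ref{eq:colim}) are weakly constructible for a common stratification.
By (S1), it suffices to check the claim after $!$-restriction to the fiber over each $D \in X^{(d)}$, and this restriction commutes with the colimit.

The restriction commutes with $f_a^R$, because $f_a$ commutes with pushforward from the fiber.
It also commutes with $f_a$.
Indeed, if $V$ is a product of exterior powers, $f_a (V \otimes \cG)$ is obtained from $\cG \boxtimes \delta$ by a smooth pullback and a proper pushforward over $X^{(d)}$.
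We are reduced to the same claim for the summand of $\sH (S)$ of weight $D$, where $S$ is the support of $D$.
There $f$ is an equivalence, by Lemma \ref{lem:ran}(1) and Proposition \ref{prop:cs}.
\end{proof}

\subsection{Whittaker Coefficients}

Let $\Poinc = \pi_{n!} \delta$, an object of $\Kir (\Bun) = \sD$. Define
\[ c_* (\cF) = \RHom (\Poinc, \cF), \qquad c_! (\cF) = R\Gamma_c (\Bun, \Poinc \otimes \cF), \qquad \cW = P (\Poinc). \]
The stack $\cN$ is the quotient of an affine space by a unipotent group.
Up to a shift, $\Poinc$ is the cone of the map between the $!$-pushforwards of the dualizing sheaves of $\chi^{-1} (1)$ and of $\cN$.
By (S1), $c_*$ commutes with colimits in $\sC$, so $\cW$ is compact.

From now on we write $M^1 \subset \cdots \subset M^n = M$ for the flag of a point of $\cN$.

\begin{lemma}\label{lem:big_cell}
Let $Z$ classify a point of $\cN$ together with subsheaves $E_1 \subset \cdots \subset E_s = M$ of fixed ranks and degrees.
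Let $\cG$ be a sheaf on $Z$ pulled back along the map recording the $E_j / E_{j-1}$.
Then $R\Gamma_c (Z, \exp (\chi) \otimes \cG)$ is unchanged if $Z$ is replaced by the open substack where $E_j \cap M^{n - \rk E_j} = 0$ for all $j$.
\end{lemma}
\begin{proof}
At a point of the complement, the saturation $E$ of some $E_j$ satisfies, for some $i$,
\[ \rk (E \cap M^{i-1}) < \rk (E \cap M^i) = \rk (E \cap M^{i+1}). \]
After stratifying, we may fix $i$ and $j$.
By base change, we may also fix $M^i$ and $M / M^i$, with their flags and the subsheaves induced by $E$ and by $E_1, \dots, E_s$.
Choose $y \in X$ where all these subsheaves are subbundles.
By the displayed condition, there is a Laurent series $u$ at $y$ with values in
\[ \mathcal{H}om \left( M / (M^i + E), \, M^i \cap E \right) \]
whose entry $M^{i+1} / M^i \to M^i / M^{i-1}$ has residue $1$.
Regluing by $1 + tu$ for $t \in \G_a$ preserves the fixed data and the graded pieces of $E_{\bullet}$, and it translates $\chi$ by $t$.
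Now apply Lemma \ref{lem:kir}(2).
\end{proof}

We use the main theorem of Nadler--Taylor \cite{NT}: \emph{with coefficients in any field, a shift of $c_*$ is $t$-exact on sheaves with nilpotent singular support and commutes with Verdier duality.}

\begin{proposition}\label{prop:coeff}\quad
\begin{enumerate}
\item There is a constructible sheaf $\cF_0 \in \sC$ with $c_* (\cF_0) \cong \Z [-b]$.
\item If $\cF \in \sC$ and $c_! (\cF) = 0$, then $c_* (\cF) = 0$.
\item We have $\cW \leq -b$.
\end{enumerate}
\end{proposition}
\begin{proof}
Consider Laumon's stack of complete flags of subsheaves $E_{\bullet} \subset M$, with $\deg E_j$ equal to the degree of $M / M^{n-j}$ on $\cN$.
It is smooth, and proper over $\Bun$ \cite{Lau2}.
Let $\cF_0$ be the pushforward of its constant sheaf, shifted by its dimension.
This sheaf is self-dual.
A Higgs field killed by the codifferential is strictly triangular for the flag, so $\cF_0 \in \sC$.
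On the open substack of Lemma \ref{lem:big_cell}, the maps $E_j \to M / M^{n-j}$ are isomorphisms.
That substack is therefore a single point, the split bundle.
The dimensions of $\cN$ and of Laumon's stack add up to $b$, so $c_! (\cF_0) = \Z [b]$.
Since $c_* (\DD \cF) = c_! (\cF)^{\vee}$, we obtain (1).

Over a field, (2) follows from the same identity and the theorem of Nadler--Taylor.
Over $\Z$, it follows by tensoring with $\Q$ and with each $\F_{\ell}$.

By (1) and the self-duality of $\cF_0$, the shift in that theorem is $c_* [b]$.
This functor is left $t$-exact over $\Z$ as well.
Indeed, suppose that $\cF \in \sC$ lies in perverse degrees $\geq 0$, and put $N = c_* (\cF) [b]$.
Then $N \otimes \Q$ lies in degrees $\geq 0$ and each $N \otimes \F_{\ell}$ in degrees $\geq -1$, so $N$ lies in degrees $\geq 0$.
As $\cW [-b]$ corepresents $c_* [b]$, its map to its own truncation in positive degrees is zero. This gives (3).
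\end{proof}

\section{Tempered Geometric Langlands Equivalence}

The goal of this section is the following form of Theorem \ref{thm:1}.

\begin{theorem}\label{thm:main}
The functor $\Phi : \sQ \to \sC$ given by the action on $\cW$ is fully faithful.
\end{theorem}

Let $\Psi = \Phi^R$. It commutes with colimits because $\cW$ is compact, and it is $\sQ$-linear because $\sQ$ is generated by dualizable objects.
Hence $\Psi \Phi = \cA \otimes (-)$ for the algebra
\[ \cA = \Psi (\cW) \in \sQ. \]
We must show that $\one \to \cA$ is an isomorphism.

\subsection{Whittaker Coefficients of Eisenstein Series}

Let $n = k + r$ with $k, r \geq 1$.
Consider the stack of extensions of vector bundles $0 \to E \to M \to E' \to 0$ with $\rk E = k$.
Let $p$ and $q$ be its maps to $\Bun$ and to $\Bun_k \times \Bun_r$.
The map $q$ is smooth, and we put $\Eis (\cG) = p_! q^* \cG [\dim q]$, where $\dim q$ is the relative dimension.
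In this subsection, $O(1)$ denotes a quantity bounded in terms of $X$ and $n$ alone.

\begin{lemma}\label{lem:degenerate}
Let $L$ be arbitrary and let $\cK$ be a degenerate object on $\cY_k$.
Then $\pi_{k!} \cK$ has an exhaustive increasing filtration with graded pieces $\Eis (\cG_t)$ for $t \geq 0$, where $\cG_t$ is supported on the locus $\deg E = k \deg L + t + O(1)$.
If $\cK \leq 0$, then $\cG_t \leq t + O(1)$.
\end{lemma}
\begin{proof}
Stratify $\cY_k$ by $t = \deg (D_1 + \cdots + D_k)$, and put $E = M_k$.
Let $\cY_i'$ be the analogue of $\cY_i$ for $\GL_k$.
The stratum maps to $\cY_k' \times \Bun_r$ by a base change of $q$.
A degenerate object is invariant under regluing by Laurent series in $\mathcal{H}om (E', E)$.
So its $*$-restriction to the stratum is the pullback, shifted by $[\dim q]$, of a Whittaker object on $\cY_k' \times \Bun_r$.
Let $\cG_t$ be the pushforward of this object to $\Bun_k \times \Bun_r$.

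The pushforward to $\cY_1' \times \Bun_r$ is right $t$-exact by Corollary \ref{cor:expansion}.
By (\ref{eq:relevant}), only bundles $E$ filtered by the $L_i (D_i)$ with all $D_i \geq 0$ occur.
Over them, the fibers of $\cY_1' \to \Bun_k$ have dimension $h^0 (E \otimes L^{-1}) \leq t + O(1)$.
The bound follows from (S2).
\end{proof}

Fix line bundles $A_i = \Omega^{c - i}$ for $1 \leq i \leq r$, with $|c| \leq n$.
Let $\mathcal{T}_e$ classify a torsion sheaf $T$ of length $e$ together with a class $\xi \in \Ext^1 (T, A_r)$.
Consider the stack of inclusions $A \subset E'$ of rank $r$ bundles of colength $e$, where $A$ has a flag with graded pieces identified with the $A_i$.
It has a map $s$ to $\mathcal{T}_e$, which records $T = E'/A$ and the image of the extension class under $A \to A_r$.
For $\cG \in \Shv (\Bun_r)$, put
\[ \Xi (\cG) = s_! \left( \exp (\chi (A)) \otimes \cG (E') \right) [re]. \]

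\begin{lemma}\label{lem:chain}
If $\cG \leq 0$, then $\Xi (\cG) \leq O(1)$.
\end{lemma}
\begin{proof}
We factor $\Xi$ as in Laumon's construction \cite{Lau1}.
Extend $\cG$ by zero to the stack $\Coh_r$ of coherent sheaves of rank $r$.
Only sheaves with $h^0 (E' \otimes A_1^{-1}) \leq e + O(1)$ contribute, and we restrict to them.
Pull back to the stack of injections $A_1 \to E'$ and shift by $[e]$. The result is $\leq O(1)$ by (S2).

Put $E'_0 = E'$. The stack of injections $A_j \to E'_{j-1}$ is the stack of extensions of $E'_j \in \Coh_{r-j}$ by $A_j$.
Locally over $\Coh_{r-j}$, it is a quotient $[\mathbf{E}^1 / \mathbf{E}^0]$ of vector bundles, with $\rk \mathbf{E}^1 - \rk \mathbf{E}^0 = e + O(1)$ by Riemann--Roch.
By Serre duality, the annihilator of $\mathbf{E}^0$ in the dual of $\mathbf{E}^1$ is $\Hom (A_{j+1}, E'_j)$.
Integrate over the extensions against the exponential of the pairing, and shift by $[\rk \mathbf{E}^1 - \rk \mathbf{E}^0]$.
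This is the perverse pullback to $\mathbf{E}^1$, followed by $\Four$ and restriction to the annihilator, so it is right $t$-exact.
Then restrict to the injective maps $A_{j+1} \to E'_j$.
By base change, the composite of these steps for $j = 1, \dots, r-1$ is $\Xi$, up to a shift by $O(1)$.
\end{proof}

\begin{proposition}\label{prop:estimate}
Let $\cG \leq 0$ be supported on one component of $\Bun_k \times \Bun_r$.
Put $e = \deg (M / M^r) - \deg E$, where $M \in \cN$.
Then $c_! (\Eis (\cG)) \leq e + O(1)$, and this complex vanishes if $e < 0$.
\end{proposition}
\begin{proof}
We may assume that $\deg E + \deg E'$ is the degree of the bundles in $\cN$.
Then $\dim q = ne + O(1)$ by Riemann--Roch.
Put $A = M^r$ and $B = M / M^r$.
By Lemma \ref{lem:big_cell}, we need only integrate over the locus $E \cap A = 0$, which is empty if $e < 0$.
A point of this locus is the same as a pair of flagged bundles $A, B$, injections $A \to E'$ and $E \to B$, and an identification
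\[ E'/A = T = B/E. \]
Indeed, $M = E' \times_T B$.
Let $\xi \in \Ext^1 (T, \Omega^{1-r})$ be the class given by $E'$, and let $v$ be the composite $\Omega^{-r} \to B \to T$.
Then
\[ \chi (M) = \chi (A) + \langle \xi, v \rangle + \chi (B). \]

\emph{Step 1.} Suppose that $\cG = \cG' \boxtimes \cG''$ with $\cG', \cG'' \leq 0$.
Dualizing $E \to B$ gives an inclusion $B^{\vee} \subset E^{\vee}$ of the kind considered in Lemma \ref{lem:chain}, with cokernel $T^{\vee} = \mathcal{E}xt^1 (T, \cO_X)$.
Under $\Ext^1 (T^{\vee}, \Omega^r) = \Hom (\Omega^{-r}, T)$, its class is $\pm v$.
So that lemma, in rank $k$, gives an object $\Xi (\cG') \leq O(1)$ on the stack of pairs $(T, v)$.
By Lemmas \ref{lem:chain} and \ref{lem:fourier}, we also have $\Four \Xi (\cG'') \leq O(1)$ on that stack.
These two objects contain shifts by $ke$ and $(r+1)e$. Base change therefore gives
\[ c_! (\Eis (\cG)) \cong R\Gamma_c \left( \Xi (\cG') \otimes \Four \Xi (\cG'') \right) [-e + O(1)]. \]
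The claim follows from (S3).

\emph{Step 2.} Now let $\cG$ be general.
Only a finite type substack of $\Bun_k$ contributes.
Stratify it by substacks that lie in Harder--Narasimhan strata and are gerbes over varieties $S$.
The fiber over a point of $S$ is the classifying stack of the connected group $\Aut (E)$.
The $*$-restriction of $\cG$ to $B\Aut (E) \times \Bun_r$ is $\leq 0$, and its perverse cohomology sheaves have the form $\Z [-\dim \Aut (E)] \boxtimes \cG''$ with $\cG''$ perverse.
By Step 1, the contribution of each point of $S$ is $\leq e + O(1)$.
So the contribution of the stratum is $\leq e + 2 \dim S + O(1)$.

It remains to bound $\dim S$.
Let $\mathcal{P}$ be the sheaf of endomorphisms of $E$ preserving its Harder--Narasimhan filtration.
The Harder--Narasimhan stratum has dimension $h^1 (\mathcal{P}) - h^0 (\mathcal{P})$, and $h^0 (\mathcal{P}) = \dim \Aut (E)$.
Thus $\dim S \leq h^1 (\mathcal{P})$.
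The bundle $\mathcal{P}$ is filtered by semistable bundles of nonnegative slope, so $H^1 (\mathcal{P} (2g x_0)) = 0$ and $h^1 (\mathcal{P}) \leq 2g k^2$.
\end{proof}

\subsection{Idempotence}

For $m \geq 0$, let $\Pi_m : \Whit_n \to \sD$ be the functor $\pi_{n!}$ for $L = \cO_X (-m x_0)$, and put $\Theta_m = \Pi_m \Pi_m^R$.
Twisting by $\cO_X (m x_0)$ identifies $\Pi_m$ with $\Det_{x_0}^{-m} \star \Pi_0$.
Since $\Pi_0$ commutes with $\Det_{x_0}$, the functor $\Pi_m$ factors through $\Pi_{m+1}$.
This gives natural transformations $\Theta_m \to \Theta_{m+1} \to \mathrm{id}$.

\begin{proposition}\label{prop:decay}
Let $\cF \in \sD$ be weakly constructible and bounded above, and let $\cZ_m$ be the cone of $\Theta_m \cF \to \cF$.
For every finite set $J$, every $V \in \Tilt^J$ and every $x \in X^J$,
\[ c_! (V_x \star \cZ_m) \leq -m + O(1), \]
where the constant is independent of $m$.
\end{proposition}
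\begin{proof}
We may assume that the entries of $V$ are products of the $\Lambda^i$ and $\Det^{-1}$.
The functor $c_! (V_x \star -)$ depends only on the restriction to a quasi-compact open substack of one component of $\Bun$.
On that component, the Euler characteristic of $M (m x_0)$ is $N = nm + O(1)$.

For large $m$, the map $\pi_1$ is a punctured vector bundle of rank $N$ over this open substack.
There the cone of $\pi_{1!} \pi_1^! \cF \to \cF$ is $\cF [2N]$, which satisfies the bound.

It remains to treat the cone of $\Theta_m \cF = \pi_{1!} \rho_{n!} \rho_{n!}^R \pi_1^! \cF \to \pi_{1!} \pi_1^! \cF$.
Locally over the whole component, $\cY_1$ is open in the zero locus of $d$ functions on a vector bundle of rank $N + d$, for some $d$.
So $\pi_1^! \cF \leq -nm + O(1)$ by (S2).
By Corollary \ref{cor:expansion}, the cone is a successive extension of objects $\pi_{k!} \cK_k$ with $k < n$, where $\cK_k$ is degenerate and $\cK_k \leq -nm + O(1)$.

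The object $V_x \star \cK_k$ has the same two properties, for a line bundle $L$ of degree $-m + O(1)$.
By Lemma \ref{lem:degenerate}, its pushforward is filtered by objects $\Eis (\cG_t)$ with $\cG_t \leq -nm + t + O(1)$ and $\deg E = -km + t + O(1)$.
Proposition \ref{prop:estimate} applies with $e = km - t + O(1)$ and gives
\[ c_! (\Eis (\cG_t)) \leq -nm + t + (km - t) + O(1) = -(n-k) m + O(1), \]
uniformly in $t$.
\end{proof}

\begin{proposition}\label{prop:idempotent}
The multiplication $\cA \otimes \cA \to \cA$ is an isomorphism.
\end{proposition}
\begin{proof}
Let $\Phi_m : \sQ^+ \to \sC$ be the restriction of $\Phi$ to the $m$-th term of (\ref{eq:invert}).
By Lemmas \ref{lem:projector} and \ref{lem:ran}, we have isomorphisms
\begin{equation}\label{eq:square}
P \circ \Pi_m \circ f \cong \Phi_m \circ \loc.
\end{equation}
They are compatible with changing $m$, since all the functors commute with $\Det_{x_0}$.
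Apply the comonad of this functor to $\cW$.
By Proposition \ref{prop:cs_families}, the left side gives $P \Theta_m \cW$.
By Lemma \ref{lem:ran}(2), the right side gives $\Phi_m \Phi_m^R \cW$.
Passing to the colimit and using (\ref{eq:colim}) and (\ref{eq:invert}), we find that the cone of $\Phi \Psi \cW \to \cW$ is $P \cZ$, where
\[ \cZ = \colim_m \operatorname{cone} (\Theta_m \cW \to \cW). \]

Let $\sD_0 \subset \sD$ be the common kernel of all the functors $c_! (V_x \star -)$.
It is a presentable localizing subcategory.
It is stable under the functors $V \star_{\cG} (-)$, because a sheaf on $X^J$ with zero stalks is zero.
Propositions \ref{prop:coeff}(3) and \ref{prop:decay} show that $\cZ \in \sD_0$.
By Lemma \ref{lem:projector}, $P \cZ \in \sD_0$.
Proposition \ref{prop:coeff}(2) now gives $c_* (V \star P \cZ) = 0$ for all $V \in \Tilt$, that is, $\Psi (P \cZ) = 0$.
So $\Psi \Phi \Psi \cW \to \Psi \cW$ is an isomorphism, and this map is the multiplication of $\cA$.
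\end{proof}

\subsection{Connectivity and Nonvanishing}

Let $\For : \sQ \to R\text{-mod}$ forget the action of $\Gv$, and put $\overline{\cA} = \For (\cA)$.
The functor $\For$ is symmetric monoidal, but over $\Z$ it need not be conservative.

\begin{lemma}\label{lem:connective}
The complex $\overline{\cA}$ lies in degrees $\leq 0$.
\end{lemma}
\begin{proof}
Let $V_0 = \bigotimes_{i<n} (\Lambda^i)^{\otimes 2g}$, and let $V$ be the product of $V_0$ with any further factors $\Lambda^i$ and $\Det^{-1}$.
By Lemmas \ref{lem:lisse} and \ref{lem:projector}, $V \star \cW \cong P (V_x \star \Poinc)$, where we place the factors at distinct points $x$.
By the Pieri rule, $V_x \star \delta = \Delta_{\lambda}$ for a single $\lambda$, which satisfies $\deg (D_{i+1} - D_i) \geq 2g$.
The points of $\cN_{\lambda}$ then have no automorphisms, so $\cN_{\lambda}$ is a smooth affine variety.
Writing $\pi$ for its map to $\Bun$, we have
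\[ \RHom_{\sQ} (\cE_V, \cA) = \RHom (V \star \cW, \cW) = R\Gamma \left( \cN_{\lambda}, \exp (-\chi) \otimes \pi^! \cW [-\dim \cN_{\lambda}] \right). \]
Since $\cW \leq -b$, (S2) shows first that $\pi^! \cW [-\dim \cN_{\lambda}] \leq 0$, and then that this complex is $\leq 0$.

Thus $V_0^{\vee} \otimes \cA$, as a presheaf on $\Tilt$, takes values in degrees $\leq 0$.
It is therefore built from objects of $\Tilt$ by colimits, and its underlying complex $V_0^{\vee} \otimes \overline{\cA}$ lies in degrees $\leq 0$.
\end{proof}

\begin{lemma}\label{lem:nonzero}
For every prime $\ell$, we have $\overline{\cA} \otimes \F_{\ell} \neq 0$.
\end{lemma}
\begin{proof}
Suppose otherwise, and regard $\cA' = \cA \otimes \F_{\ell}$ as an algebra in $\Rep \otimes \F_{\ell}$.
The projection formula for the forgetful functor gives $\cA' \otimes \cO (\Gv) = 0$.
The unit is compact, so the map $\F_{\ell} \to \cA' \otimes N$ is zero for some finite-dimensional submodule $N \subset \cO (\Gv_{\F_{\ell}})$ containing the constants.

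Let $\St$ be the Weyl module over $\Z$ with highest weight $(\ell^a - 1)(n-1, \dots, 1, 0)$.
Its reduction is a Steinberg module.
For large $a$, the module $\St \otimes (N / \F_{\ell})^{\vee}$ has a good filtration, by the tensor identity and Kempf vanishing \cite{Jan}.
Hence $\St \otimes \F_{\ell} \to \St \otimes N$ splits.
The map $\St \otimes \F_{\ell} \to \St \otimes \cA'$ therefore factors through the zero map to $\St \otimes N \otimes \cA'$.
It corresponds to the identity of the $\cA'$-module $\St \otimes \cA'$, so this module is zero.

It follows that $(\St \star \cW) \otimes \F_{\ell} = 0$.
Take $\cF_0$ as in Proposition \ref{prop:coeff}(1).
The complex $\RHom (\St \star \cW, \St \star \cF_0) = c_* ((\St^{\vee} \otimes \St) \star \cF_0)$ is perfect, because $\cF_0$ is constructible.
It vanishes modulo $\ell$, so it vanishes rationally.
But over $\Q$ it has $c_* (\cF_0) \otimes \Q \neq 0$ as a direct summand.
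\end{proof}

\begin{lemma}\label{lem:fibers}
Let $R_0 = H^0 (R)$. For every prime $\ell$, the scheme $\operatorname{Spec} R_0 / \ell$ is irreducible, and its generic point is not a minimal prime of $R_0$.
\end{lemma}
\begin{proof}
The scheme $\operatorname{Spec} R_0$ is $\Hom (\pi_1 (X), \GL_n)$. The claim is clear if $g = 0$ or $n = 1$.
If $g = 1$, the variety of commuting pairs is irreducible in every characteristic \cite{MT}, and a generic pair is diagonalizable and lifts to characteristic zero.

Let $g, n \geq 2$.
Over any algebraically closed field, the representation variety has dimension $(2g-1) n^2 + 1$ and exactly one component of that dimension \cite[Theorem 1.8]{LS}.
The product of commutators takes values in $\mathrm{SL}_n$, so $\operatorname{Spec} R_0$ is locally cut out of $\Gv^{2g}$ by $n^2 - 1$ equations.
By Krull's theorem, the fibers have no smaller components.
Finally, the generic point of the fiber at $\ell$ has codimension $n^2$ in $\Gv^{2g}$, so it is not a minimal prime of $R_0$.
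\end{proof}

\subsection{Completing the Proof}

We use the following consequence of the Betti geometric Langlands equivalence \cite{GLC}: \emph{with complex coefficients, the action of $\operatorname{QCoh} (\Loc_{\C})$ on the Whittaker sheaf is fully faithful.}
Thus $\one \to \cA$ becomes an isomorphism after tensoring with $\C$, and hence after tensoring with $\Q$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $R \to \overline{\cA}$ is an isomorphism.
By Proposition \ref{prop:idempotent} and Lemma \ref{lem:connective}, $\cA_0 = \overline{\cA} \otimes_R R_0$ is an idempotent $R_0$-algebra in degrees $\leq 0$.
Its fiber at a prime $\fp$ is either zero or the residue field $\kappa (\fp)$.
Let $\Sigma$ be the set of primes where it is zero.
Derived fibers detect zero objects over the noetherian ring $R_0$.
They do so over $R$ as well, since $R$ has finitely many cohomology groups.
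So it suffices to show that $\Sigma$ is empty.

The set $\Sigma$ is stable under specialization.
Indeed, the modules over an idempotent algebra form a full subcategory that is stable under extensions and limits.
If $\fp \notin \Sigma$, this subcategory contains $\kappa (\fp)$, and hence the completed local ring at $\fp$.
By faithful flatness of the completion, no generization of $\fp$ lies in $\Sigma$.

Suppose that $\fp$ is a minimal element of $\Sigma$, and let $U$ be the punctured spectrum of $(R_0)_{\fp}$.
The fibers of $(\cA_0)_{\fp}$ are nonzero exactly on $U$, so $(\cA_0)_{\fp} \cong R\Gamma (U, \cO)$.
This complex lies in degrees $\leq 0$.
By Grothendieck's nonvanishing theorem for top local cohomology, $\fp$ has height at most one.
By the characteristic zero case, $\fp$ contains a prime number $\ell$.
Lemma \ref{lem:fibers} forces $\fp$ to be the generic point of $\operatorname{Spec} R_0 / \ell$.
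Then $\Sigma$ contains this whole fiber, so $\overline{\cA} \otimes \F_{\ell} = 0$.
This contradicts Lemma \ref{lem:nonzero}. Hence $\Sigma$ is empty.

Now let $\mathcal{I}$ be the fiber of $\one \to \cA$ in $\sQ$. We have shown that $\For (\mathcal{I}) = 0$.
The unit $\one$ is the totalization of its cobar resolution $(\For^R \For)^{\bullet + 1} (\one)$.
Indeed, after applying $\RHom (\cE_V, -)$, this says that the Hochschild complex computes $R\Gamma (\Gv, V^{\vee} \otimes R)$.
By adjunction, $\RHom (\mathcal{I}, \one) = 0$, so the map $\mathcal{I} \to \one$ is zero.
But $\mathcal{I} \otimes \cA = 0$ by idempotence, so this map becomes an isomorphism after tensoring with $\mathcal{I}$.
Therefore $\mathcal{I} = 0$.
\end{proof}

The essential image of $\Phi$ is $\sC^{\temp}$.
Since $\Psi$ commutes with colimits, the isomorphism $\Psi \Phi \cong \mathrm{id}$ survives any extension of scalars.
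This proves Theorem \ref{thm:1}.

\begin{proof}[Proof of Corollary \ref{cor:1}]
The local system $\sigma$ gives a symmetric monoidal functor $\sQ \to \Bbbk\text{-mod}$.
Its right adjoint identifies $\Bbbk\text{-mod}$ with the modules over a commutative algebra $\cO_{\sigma} \in \sQ$.
By definition, Hecke eigensheaves with eigenvalue $\sigma$ are the objects of $\sC \otimes_{\sQ} \Bbbk\text{-mod}$, that is, the $\cO_{\sigma}$-modules in $\sC$.
So (1) follows from Theorem \ref{thm:1}.

For (2), suppose that $\cF \in \sC$ and $\Psi (\cF) = 0$.
By (\ref{eq:square}) and Proposition \ref{prop:cs_families}, $\Pi_m^R \cF = 0$ for all $m$.
By Corollary \ref{cor:expansion} and Lemma \ref{lem:degenerate}, the sheaves $\pi_{1!} \pi_1^! \cF$ for $L = \cO_X (-m x_0)$ lie in the localizing subcategory generated by Eisenstein series.
Their colimit over $m$ is $\cF$, because the infinite-dimensional sphere is contractible.
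So $\cF$ is left orthogonal to every cuspidal sheaf.

For any $\cF \in \sC$, this applies to the cone of $\Phi \Psi \cF \to \cF$.
Hence $\RHom (\cF, \cF') \cong \RHom (\Psi \cF, \Psi \cF')$ whenever $\cF' \in \sC$ is cuspidal.
By the bar resolution, the same holds for morphisms of $\cO_{\sigma}$-modules.
Thus $c_*$ is fully faithful from cuspidal $\sigma$-eigensheaves to $\Bbbk\text{-mod}$.
\end{proof}

\begin{thebibliography}{AGKRRV}

\bibitem[AGKRRV]{AGKRRV}
D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum and Y. Varshavsky, {\it The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support}, arXiv:2010.01906.

\bibitem[BZN]{BZN}
D. Ben-Zvi and D. Nadler, {\it Betti geometric Langlands}, in {\it Algebraic geometry: Salt Lake City 2015}, Proc. Sympos. Pure Math. 97.2, Amer. Math. Soc., 2018.

\bibitem[Ber]{Ber}
D. Beraldo, {\it On the extended Whittaker category}, Selecta Math. {\bf 25} (2019).

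\bibitem[BGMRR]{BGMRR}
R. Bezrukavnikov, D. Gaitsgory, I. Mirkovi\'c, S. Riche and L. Rider, {\it An Iwahori--Whittaker model for the Satake category}, J. \'Ec. polytech. Math. {\bf 6} (2019), 707--735.

\bibitem[CvdHS]{CvdHS}
R. Cass, T. van den Hove and J. Scholbach, {\it Exponential motives on the affine Grassmannian}, arXiv:2603.23435.

\bibitem[DT]{DT}
G. Dhillon and J. Taylor, {\it The universal monodromic Arkhipov--Bezrukavnikov equivalence}, arXiv:2501.14156.

\bibitem[FR]{FR}
J. F\ae rgeman and S. Raskin, {\it Non-vanishing of geometric Whittaker coefficients for reductive groups}, arXiv:2207.02955.

\bibitem[FS]{FS}
L. Fargues and P. Scholze, {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[FGV1]{FGV1}
E. Frenkel, D. Gaitsgory and K. Vilonen, {\it Whittaker patterns in the geometry of moduli spaces of bundles on curves}, Ann. of Math. (2) {\bf 153} (2001), 699--748.

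\bibitem[FGV2]{FGV2}
E. Frenkel, D. Gaitsgory and K. Vilonen, {\it On the geometric Langlands conjecture}, J. Amer. Math. Soc. {\bf 15} (2002), 367--417.

\bibitem[Gai1]{GaiV}
D. Gaitsgory, {\it On a vanishing conjecture appearing in the geometric Langlands correspondence}, Ann. of Math. (2) {\bf 160} (2004), 617--682.

\bibitem[Gai2]{GaiJ}
D. Gaitsgory, {\it On de Jong's conjecture}, Israel J. Math. {\bf 157} (2007), 155--191.

\bibitem[Gai3]{GaiO}
D. Gaitsgory, {\it Outline of the proof of the geometric Langlands conjecture for $GL_2$}, Ast\'erisque {\bf 370} (2015), 1--112.

\bibitem[Gai4]{GaiW}
D. Gaitsgory, {\it The local and global versions of the Whittaker category}, Pure Appl. Math. Q. {\bf 16} (2020), 775--904.

\bibitem[GKRV]{GKRV}
D. Gaitsgory, D. Kazhdan, N. Rozenblyum and Y. Varshavsky, {\it A toy model for the Drinfeld--Lafforgue shtuka construction}, Indag. Math. {\bf 33} (2022), 39--189.

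\bibitem[GL]{GL}
D. Gaitsgory and S. Lysenko, {\it Metaplectic Whittaker category and quantum groups: the ``small'' FLE}, arXiv:1903.02279.

\bibitem[GLC]{GLC}
D. Gaitsgory and S. Raskin, in part with D. Arinkin, D. Beraldo, J. Campbell, L. Chen, J. F\ae rgeman, K. Lin and N. Rozenblyum, {\it Proof of the geometric Langlands conjecture I--V}, arXiv:2405.03599, 2405.03648, 2409.07051, 2409.08670, 2409.09856.

\bibitem[HM]{HM}
C. Heyer and L. Mann, {\it 6-functor formalisms and smooth representations}, arXiv:2410.13038.

\bibitem[Jan]{Jan}
J. C. Jantzen, {\it Representations of algebraic groups}, 2nd ed., Math. Surveys Monogr. 107, Amer. Math. Soc., 2003.

\bibitem[KS]{KS}
M. Kashiwara and P. Schapira, {\it Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[Lau1]{Lau1}
G. Laumon, {\it Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. {\bf 54} (1987), 309--359.

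\bibitem[Lau2]{Lau2}
G. Laumon, {\it Faisceaux automorphes li\'es aux s\'eries d'Eisenstein}, in {\it Automorphic forms, Shimura varieties, and $L$-functions, Vol. I}, Academic Press, 1990, 227--281.

\bibitem[LS]{LS}
M. W. Liebeck and A. Shalev, {\it Fuchsian groups, finite simple groups and representation varieties}, Invent. Math. {\bf 159} (2005), 317--367.

\bibitem[MV]{MV}
I. Mirkovi\'c and K. Vilonen, {\it Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. (2) {\bf 166} (2007), 95--143.

\bibitem[MT]{MT}
T. S. Motzkin and O. Taussky, {\it Pairs of matrices with property L. II}, Trans. Amer. Math. Soc. {\bf 80} (1955), 387--401.

\bibitem[NT]{NT}
D. Nadler and J. Taylor, {\it The Whittaker functional is a shifted microstalk}, Transform. Groups {\bf 30} (2025), 1425--1450; corrected version, arXiv:2206.09216.

\bibitem[NY]{NY}
D. Nadler and Z. Yun, {\it Spectral action in Betti geometric Langlands}, Israel J. Math. {\bf 232} (2019), 299--349.

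\bibitem[San]{San}
C. Sandvik, {\it A Betti geometric Casselman--Shalika equivalence}, arXiv:2604.01423.

\bibitem[Sch]{Sch}
J. Sch\"urmann, {\it Topology of singular spaces and constructible sheaves}, Monografie Matematyczne 63, Birkh\"auser, 2003.

\end{thebibliography}
\end{document}
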